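# Horospherical invariant measures for arbitrary Zariski dense subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be any Zariski dense discrete subgroup of a semisimple real algebraic group. We prove that the recurrent set of a regular diagonal flow carries at most one horospherically invariant Radon measure, up to scaling and a finite ergodic decomposition, and we determine exactly when it carries one. We also classify the invariant measures over the conical limit set of every Zariski dense transverse group. For Zariski dense Hitchin groups we classify them on the whole homogeneous space.

## 1. Introduction

Let G be a connected noncompact semisimple real algebraic group. Fix a maximal compact subgroup K, a minimal parabolic subgroup P=MAN, the positive chamber 𝔞⁺ and the simple roots Δ. Let κ be the Cartan projection and σ the Iwasawa cocycle, defined by $gk\in Ke^{\sigma(g,kP)}N$.

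Throughout, Γ<G is discrete and Zariski dense. It has a limit set Λ⊂G/P, a limit cone $\mathcal L_\Gamma$ and a growth indicator $\psi_\Gamma$. For v∈int 𝔞⁺ put

$$\mathcal E=\{\Gamma g: gP\in\Lambda\},\qquad \mathcal R_v=\{x\in\Gamma\backslash G: xe^{t_nv}\text{ is bounded for some }t_n\to+\infty\}.$$

Measures are nonzero and Radon. A measure is *carried* by a set if the complement is null.

For nonempty θ⊂Δ, let $\mathcal F_\theta=G/P_\theta$ and $\mathfrak a_\theta=\bigcap_{\alpha\notin\theta}\ker\alpha$. Let $\kappa_\theta,\sigma_\theta$ be the orthogonal projections of κ, σ to $\mathfrak a_\theta$. The group G acts on $\mathcal H_\theta=\mathcal F_\theta\times\mathfrak a_\theta$ by $g(\xi,u)=(g\xi,u+\sigma_\theta(g,\xi))$.

For $\psi\in\mathfrak a_\theta^*$, a probability measure ν on $\mathcal F_\theta$ is *ψ-conformal* if $\nu(\gamma E)=\int_Ee^{-\psi(\sigma_\theta(\gamma,\xi))}d\nu(\xi)$ for all γ∈Γ and Borel E. Equivalently, the *Burger–Roblin measure*

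$$d\mu_\nu=e^{\psi(u)}\,d\nu(\xi)\,du$$

is Γ-invariant. Note that $\mathcal H_\Delta=G/MN$. We use the standard correspondence between Γ-invariant measures on G/N (or G/MN) and N-invariant (or MN-invariant) measures on Γ\G. It preserves ergodicity.

### Previous results

The classical theorems are due to Furstenberg, Veech and Dani for lattices, and to Burger, Roblin and Winter in rank one. In higher rank and infinite volume, the best results I know are the following.

* **Landesberg–Lee–Lindenstrauss–Oh [LLLO].** Let G be a product of rank one groups with M connected, and let Γ be Borel Anosov. Then N is uniquely ergodic on $\mathcal R_v$ if rank G≤3 and $v\in\operatorname{int}\mathcal L_\Gamma$. Otherwise $\mathcal R_v$ carries no N-invariant measure. For general Γ in such a product, they prove that ergodic measures on $\mathcal R_v$ are P-quasi-invariant.
* **Choi–Kim [CK1, CK2].** For any G and Borel Anosov Γ, the N-ergodic measures *on* $\mathcal E$ are the ergodic components of Burger–Roblin measures. More generally, they classify the Γ-ergodic measures on $\mathcal H_\theta$ over the conical limit set of a *hypertransverse* group. This is a transverse group that also acts properly on a proper Gromov hyperbolic space, with equivariantly homeomorphic limit set. Outside $\mathcal E$ they treat products of rank one groups, and remark that their conclusion there does not seem to hold for general G.

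### New results

The first theorem removes both hypotheses from the main theorem of [LLLO]. Unlike [CK2], it assumes no transversality or hyperbolicity.

**Theorem A.** *Let Γ<G be any Zariski dense discrete subgroup and v∈int 𝔞⁺ a unit vector.*

1. *The set $\mathcal R_v$ carries an N-invariant measure if and only if $v\in\operatorname{int}\mathcal L_\Gamma$ and, for some R>0,*
$$\sum_{\gamma\in\Gamma,\ \operatorname{dist}(\kappa(\gamma),\mathbb Rv)\le R}e^{-\psi_\Gamma(v)\|\kappa(\gamma)\|}=\infty.\tag{1}$$
2. *In that case $\mathcal R_v$ carries exactly one MN-invariant measure up to scaling. It is the Burger–Roblin measure of a ψ-conformal measure on Λ, with $\psi\ge\psi_\Gamma$ and $\psi(v)=\psi_\Gamma(v)$.*
3. *This measure has at most [M:M°] ergodic components for N, and M permutes them transitively. Up to scaling, they are all the N-ergodic measures carried by $\mathcal R_v$. In particular, N is uniquely ergodic on $\mathcal R_v$ if M is connected.*

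For Borel Anosov Γ and $v\in\operatorname{int}\mathcal L_\Gamma$, condition (1) holds exactly when rank G≤3 [BLLO, Thm. 1.6]. This recovers the rank dichotomy of [LLLO].

In general (1) can hold in any rank. For example, it holds for all $v\in\operatorname{int}\mathcal L_\Gamma$ when Γ is the product of a Zariski dense Hitchin subgroup of SL₃(ℝ) with finitely many Zariski dense convex cocompact rank one groups. The reason is that, in a convex cocompact group, annuli of a fixed large width contribute uniformly to the critical Poincaré series.

The group Γ is *θ-transverse* if α(κ(γ))→∞ as γ→∞ in Γ for each α∈θ, and distinct limit points in $\mathcal F_{\theta\cup\mathrm i\theta}$ are transverse. Here i is the opposition involution. Let $\Lambda^c_\theta\subset\mathcal F_\theta$ be the conical limit set. The next theorem removes the auxiliary hyperbolic space from the general theorem of [CK2].

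**Theorem B.** *Let Γ be θ-transverse. Up to scaling, the Γ-ergodic invariant measures carried by $\Lambda^c_\theta\times\mathfrak a_\theta$ are exactly the $\mu_\nu$ for which ν is ψ-conformal and $\sum_{\gamma\in\Gamma}e^{-\psi(\kappa_\theta(\gamma))}=\infty$. If θ=Δ, each has finitely many N-ergodic components, and these are all the N-ergodic measures carried by $\{\Gamma g:gP\in\Lambda^c_\Delta\}$.*

Let w₀ be the longest Weyl element. We say that a Borel Anosov group has *generic triples* if the following holds: whenever x,y,z∈Λ are distinct and (x,z)=(gP,gw₀P), the flag y is transverse to gsP for every Weyl element s. This is automatic in products of rank one groups.

**Theorem C.** *Let Γ be Borel Anosov with generic triples, for instance a Zariski dense Hitchin subgroup of $\mathrm{PSL}_d(\mathbb R)$. Then every N-orbit outside $\mathcal E$ is closed. Up to scaling, every N-ergodic measure on the whole of Γ\G is either an ergodic component of a Burger–Roblin measure on $\mathcal E$ or the invariant measure on a closed N-orbit. This conclusion fails for some Zariski dense Borel Anosov subgroups of SL₃(ℝ).*

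I do not classify measures on the full Weyl chamber recurrent set of a general non-transverse group.

### Method

Moving points by conjugates γhγ⁻¹ of a loxodromic element comes from [LL, LLLO]. First showing that typical points approach the axis of h is the strategy of [CK1, CK2]. A Vitali lemma for shadows in a tube appears in [BLLO].

The main point here is that a large power of h undoes the enlargement in a Vitali lemma. This replaces both the Besicovitch property used in [LLLO] and the hyperbolic geometry used in [CK2].

### Quoted results

Besides standard structure theory, we use the following.

* **(F1)** [Be] Λ is the unique Γ-minimal subset of G/P. It contains the attracting points of the loxodromic elements of Γ. The cone $\mathcal L_\Gamma$ is convex with nonempty interior, and is the closure of the union of the rays through their Jordan projections. The set κ(Γ) lies within bounded distance of $\mathcal L_\Gamma$.
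* **(F2)** [GR, Thms. 2 and 1.9; see LO, §3] Every Γ-minimal subset of G/AN is M°-invariant. The elements of M exp(int 𝔞⁺) that are G-conjugate to elements of Γ generate a group whose closure contains M°A.
* **(F3)** [Q1; Q2, Thms. 8.1, 8.4] The function $\psi_\Gamma$ is homogeneous, concave, and finite on $\mathcal L_\Gamma$. If a ψ-conformal measure on G/P exists, then $\psi\ge\psi_\Gamma$. If $\psi\ge\psi_\Gamma$ with equality at a point of int 𝔞⁺, then one exists on Λ.
* **(F4)** [Kn, Thm. 7.53] M=ZM° for a finite central subgroup Z of M.

## 2. Linear estimates

We treat two settings together:

* **(I)** θ=Δ and Q=N.
* **(II)** θ is arbitrary and $Q=\{p\in P_\theta:\sigma_\theta(p,eP_\theta)=0\}$.

Put X=G/Q and $L=P_\theta/Q$. In (I), L=MA. In (II), $X=\mathcal H_\theta$ and $L=A_\theta:=\exp\mathfrak a_\theta$. The group L acts on the right, making $\pi:X\to\mathcal F_\theta$ a principal bundle. Let Z be as in (F4) in setting (I), and trivial in (II). Then $ZA_\theta$ is central in L.

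For α∈θ, let $V_\alpha$ be the Tits representation. It is irreducible, its highest restricted weight is a positive multiple of the fundamental weight of α, and the corresponding weight space is a line.

We use a finite family $(V_j)$ of irreducible representations. In (II) it consists of the $V_\alpha$, α∈θ. In (I) we add the nontrivial irreducible summands of a representation having a vector with stabilizer N, which exists by Chevalley's theorem.

Let $\chi_j$ be the highest restricted weight of $V_j$. Its weight space $E_j$ is the space of N-fixed vectors. Choose Euclidean norms for which K acts orthogonally and A symmetrically. The operator norm of g on $V_j$ is then $\|g\|_j=e^{\chi_j(\kappa(g))}$. Put $|g|=\sum_j\log\|g\|_j$.

For x=gQ, let $x_j=g|_{E_j}\in\operatorname{Hom}(E_j,V_j)$. It is defined up to sign and is a multiple of an isometric embedding. We use the Hilbert–Schmidt norm, scaled so that isometric embeddings have norm one. There is a proper map $\tau:X\to\mathfrak a_\theta$ with $|x_j|=e^{\chi_j(\tau(x))}$, and

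$$\tau(gx)=\tau(x)+\sigma_\theta(g,\pi x),\qquad \tau(xe^u)=\tau(x)+u.$$

The map $x\mapsto(\pm x_j)_j$ is an immersion. Hence $\sum_j|dx_j|^2/|x_j|^2$ is a Riemannian metric on X. It is invariant under the transitive action of K×L, and τ is Lipschitz for it. It induces a bi-invariant metric $d_L$ on L with $d(x\ell,x\ell')\le d_L(\ell,\ell')$. Write B(x,r) for open balls in X.

By (F1), (F2) and (F4), if $\pi z_0$ lies in the image $\Lambda_\theta$ of Λ, then

$$\text{every Γ-orbit in }X\text{ meets }B(z_0,r)ZA_\theta,\text{ for every }r>0.\tag{2}$$

Indeed, an orbit closure in the compact space $X/A_\theta$ contains a minimal set. That set projects onto $\Lambda_\theta$, and in (I) it is M°-invariant.

Define the *defect* and, following [Q2], the *shadows* by

$$D(g,x)=\max_j\log\frac{\|g\|_j|x_j|}{|gx_j|}\ge0,\qquad O_R(g)=\{g\xi:\xi\in\mathcal F_\theta,\ D(g,\xi)\le R\}.$$

This makes sense because D(g,x) depends only on πx. We have $D(gg',x)\le D(g,g'x)+D(g',x)$. Since the $\chi_j$ span $\mathfrak a_\theta^*$,

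$$\sigma_\theta(g,\pi x)=\kappa_\theta(g)+O(D(g,x)).\tag{3}$$

**Lemma 1.** *If D(g,z)≤R and $r\le e^{-R}/2$, then D(g,·)≤R+1 on B(z,r), and $gB(z,r)\subset B(gz,2e^Rr)$.*

*Proof.* The functions $|gx_j|/(\|g\|_j|x_j|)$ are 1-Lipschitz in x. So they are at least $e^{-R}/2$ on the ball. The derivative of g at x has norm at most $e^{D(g,x)}$, which is at most $2e^R$ there. ∎

Call a sequence $(g_n)$ *regular* if $\alpha(\kappa(g_n))\to\infty$ for all α∈θ. Multiplication by bounded elements changes κ by a bounded amount, so it preserves regularity.

**Lemma 2.** *Let $(g_n)$ be regular. Then $\operatorname{diam}O_R(g_n)\to0$. If $D(g_n,z)$ is bounded and f∈G is fixed, then $D(fg_n,z)-D(g_n,z)\to0$.*

*Proof.* Write $g_n=k_ne^{\kappa(g_n)}k_n'$. It suffices to treat subsequences with $k_n\to k$ and $k_n'\to k'$. Then $g_n/\|g_n\|_j\to T_j=k\Pi_jk'$, where $\Pi_j$ is the orthogonal projection to $E_j$. Hence $O_R(g_n)$ shrinks to $kP_\theta$.

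Bounded defect gives $T_jz_j\ne0$. By the Iwasawa decomposition of fk, the element f multiplies all lengths in $kE_j$ by one constant. Thus $\|fT_j\|/|fT_jz_j|=\|T_j\|/|T_jz_j|$, which gives the second claim. ∎

The next lemma is a standard use of Zariski density, as in [Be, Q1].

**Lemma 3.** *There are a finite set Φ⊂Γ and $R_*>0$ such that, for all g,g′∈G and z∈X:*

* *(a) some f∈Φ has $D(g,fz)\le R_*$;*
* *(b) some f∈Φ has $\|\kappa_\theta(gfg')-\kappa_\theta(g)-\kappa_\theta(g')\|\le R_*$.*

*Proof.* Let $T_j,T_j'$ be endomorphisms of $V_j$ of norm one. By irreducibility, $\{f:T_jfT_j'\ne0\text{ for all }j\}$ is a nonempty Zariski open set, so it meets Γ. By compactness there are a finite Φ and c>0 such that, for all such tuples, some f∈Φ has $\|T_jfT_j'\|\ge c$ for all j.

Take $T_j=g/\|g\|_j$. For (a) take $T_j'=z_j\Pi_j/|z_j|$, and for (b) take $T_j'=g'/\|g'\|_j$. ∎

## 3. Ordered pairs

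Let Γ₀<G be discrete and let $W\subset\mathfrak a_\theta$ be a linear subspace. Put

$$\Gamma_0(R)=\{\gamma\in\Gamma_0:\operatorname{dist}(\kappa_\theta(\gamma),W)\le R\}.$$

Let $\Lambda_{W,R}$ be the set of points lying in $O_R(\gamma)$ for infinitely many γ∈Γ₀(R). Then $\Lambda_W=\bigcup_R\Lambda_{W,R}$ is a Γ₀-invariant Borel set.

**Definition.** The pair (Γ₀,W) is *ordered* if the following hold for every R.

* (i) Every sequence of distinct elements of Γ₀(R) is regular.
* (ii) There is C with the following property. If γ,γ′∈Γ₀ satisfy |γ|≤|γ′|, $O_R(\gamma)\cap O_R(\gamma')\neq\emptyset$ and $\operatorname{dist}(\kappa_\theta(\gamma')-\kappa_\theta(\gamma),W)\le R$, then δ=γ⁻¹γ′ satisfies $\|\gamma\|_j\|\delta\|_j\le e^C\|\gamma'\|_j$ for all j.

By (i), only finitely many γ∈Γ₀(R) have |γ| below a given bound.

In the situation of (ii), the j-th terms of D(δ,z) and D(γ,δz) are nonnegative, and their sum is at most D(γ′,z)+C. Consequently

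$$D(\delta,z)\le D(\gamma',z)+C,\quad O_R(\gamma')\subset O_{R+C}(\gamma),\quad \kappa_\theta(\delta)=\kappa_\theta(\gamma')-\kappa_\theta(\gamma)+O(C).\tag{4}$$

**Lemma 4.** *Let (Γ₀,W) be ordered. For every R there is R′ such that each finite S⊂Γ₀(R) has a subset S′ whose shadows $O_R(\gamma)$ are disjoint and which satisfies $\bigcup_SO_R(\gamma)\subset\bigcup_{S'}O_{R'}(\gamma)$.*

*Proof.* Go through S in order of nondecreasing |γ|. Keep an element if its shadow misses the shadows already kept. Then apply (4), with (ii) used for 2R. ∎

**Lemma 5.** *Let θ=Δ, v∈int 𝔞⁺ and W=ℝv. For every discrete Γ₀, the pair (Γ₀,W) is ordered. Moreover, $\Gamma_0g\in\mathcal R_v$ if and only if $gP\in\Lambda_W$.*

*Proof.* We first show that, for k∈K,

$$kP\in O_R(\gamma)\ \Longrightarrow\ \gamma=ke^{\kappa(\gamma)}b,\text{ with }b\text{ bounded in terms of }R.\tag{5}$$

Choose k′∈K with $\gamma k'=ke^un$, where n∈N. By (3), u=κ(γ)+O(1). Let $e_\alpha$ be a unit vector in $E_\alpha$. Applying the transpose of $e^un$ to it gives

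$$|n^{T}e_\alpha|\le\|\gamma\|_\alpha e^{-\chi_\alpha(u)}\le e^R.$$

The element $n^T$ lies in the opposite unipotent group. The orbit of $(e_\alpha)_{\alpha\in\Delta}$ under that group is free, and it is closed because the group is unipotent. So n is bounded, proving (5).

For γ∈Γ₀(R) we have κ(γ)=tv+O(1) with t≥0. By discreteness t→∞ along distinct elements, which gives (i).

In (ii) we have κ(γ′)−κ(γ)=tv+O(1), and |γ|≤|γ′| lets us take t≥0. Apply (5) to γ and γ′ with the same k. We get $\delta=b_1e^{tv}b_2$ with $b_1,b_2$ bounded. So κ(δ)=κ(γ′)−κ(γ)+O(1), proving (ii).

Suppose $gP=kP\in\Lambda_W$. By (5), $\Gamma_0k\in\mathcal R_v$. Since $\mathcal R_v$ is P-invariant, it contains Γ₀g. Conversely, if $\Gamma_0g\in\mathcal R_v$, there are elements $\gamma_n=ge^{t_nv}b_n$ of Γ₀ with $t_n\to\infty$ and $b_n$ bounded. Both $\kappa(\gamma_n)-t_nv$ and $D(\gamma_n,b_n^{-1}P)$ are bounded, so $gP\in\Lambda_W$. ∎

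**Lemma 6.** *If Γ₀ is θ-transverse and $W=\mathfrak a_\theta$, then (Γ₀,W) is ordered and $\Lambda_W=\Lambda^c_\theta$.*

*Proof.* We recall the standard description of limits. A flag $p\in\mathcal F_{\theta\cup\mathrm i\theta}$ determines, for each α∈θ, a line $p_\alpha$ and a hyperplane $p^\alpha\supset p_\alpha$ in $V_\alpha$. For distinct limit points p,q we have $q_\alpha\not\subset p^\alpha$. Every sequence of distinct elements of Γ₀ has a subsequence with $g_n\to q$ and $g_n^{-1}\to p$, where p,q are limit points. Every limit of $g_n/\|g_n\|_\alpha$ then has image $q_\alpha$ and kernel $p^\alpha$.

Condition (i) is part of transversality. Suppose (ii) fails. Then there are $\xi_n\in O_R(\gamma_n)\cap O_R(\gamma_n')$ with $|\gamma_n|\le|\gamma_n'|$, and α∈θ, such that $\delta_n=\gamma_n^{-1}\gamma_n'$ satisfies

$$\|\gamma_n\delta_n\|_\alpha\big/\big(\|\gamma_n\|_\alpha\|\delta_n\|_\alpha\big)\to0.$$

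Thus $\gamma_n$ and $\delta_n$ leave every finite set, and hence so does $\gamma_n'$. Pass to a subsequence with

$$\gamma_n^{-1}\to p,\quad\gamma_n'^{-1}\to p',\quad\delta_n\to q,\quad\delta_n^{-1}\to q',\quad\gamma_n^{-1}\xi_n\to\zeta,\quad\gamma_n'^{-1}\xi_n\to\zeta'.$$

The vanishing of the ratio forces q=p. Bounded defect gives $\zeta_\alpha\not\subset p^\alpha$ and $\zeta'_\alpha\not\subset p'^\alpha$.

If q′=p′, then $\gamma_n^{-1}\xi_n=\delta_n\gamma_n'^{-1}\xi_n$ gives $\zeta_\alpha=q_\alpha\subset p^\alpha$, which is false. So q′≠p′. But then $\gamma_n=\gamma_n'\delta_n^{-1}$ gives $|\gamma_n|=|\gamma_n'|+|\delta_n^{-1}|+O(1)$. Since $|\delta_n^{-1}|\to\infty$, this contradicts $|\gamma_n|\le|\gamma_n'|$.

Finally, points of $\Lambda_W$ are limit points, by the proof of Lemma 2. A limit point ξ lies in $\Lambda_W$ exactly when, for some sequence, $\gamma_n^{-1}\xi$ and $\gamma_n^{-1}$ converge to different limit points. This is the definition of a conical limit point. ∎

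## 4. Quasi-invariance

**Theorem 7.** *Let (Γ₀,W) be ordered, and let Γ be a Zariski dense normal subgroup of Γ₀. Let μ be a Γ-invariant ergodic measure on X carried by $\pi^{-1}\Lambda_W$. Then μ(·ℓ) is proportional to μ for every ℓ∈L°.*

With Lemma 5, this also extends the normal subgroup theorem [LLLO, Thm. 5.1] to every G.

We use the following consequence of invariance twice. Suppose Θ is defined on a Borel set Y, agrees with an element of Γ on each piece of a finite Borel partition, and is at most q-to-one. Then

$$\mu(\Theta(Y))\ge\mu(Y)/q.\tag{6}$$

### Step 1: typical points return near a prescribed point

**Proposition 8.** *Under the hypotheses of Theorem 7, fix $z_0\in\pi^{-1}\Lambda_\theta$. There is R₀ with the following property. For every r>0 there are m∈Z and $w\in\mathfrak a_\theta$ such that μ is carried by the union of the sets*

$$\gamma B(z_0me^u,r),\qquad\gamma\in\Gamma_0,\quad D(\gamma,z_0)\le R_0,\quad u\in w+W.\tag{7}$$

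It is essential that R₀ does not depend on r.

*Proof.* Put $R_0=R_*+1+\max_{f\in\Phi}D(f,z_0)$. For each γ∈Γ₀ choose $f_\gamma\in\Phi$ with $D(\gamma,f_\gamma z_0)\le R_*$. Then $D(\gamma f_\gamma,z_0)\le R_0-1$. We may assume r is so small that

$$fB(z_0,r)\subset B(fz_0,e^{-R_*}/2)\quad\text{for all }f\in\Phi.$$

By (2) and compactness of $X/A_\theta$, there are a finite set Ψ⊂Γ and a Borel map $z\mapsto g_z\in\Psi$ with

$$g_zz\in B(z_0,r/2)ZA_\theta\quad\text{for all }z\in X.$$

Choose $R\ge R_*+1$ and a compact set $\Omega\subset\pi^{-1}\Lambda_{W,R}$ of positive measure. Let R′ be given by Lemma 4. For each n, that lemma gives a finite set $S_n\subset\{\gamma\in\Gamma_0(R):|\gamma|\ge n\}$ whose shadows $O_R(\gamma)$ are disjoint and for which

$$\Omega_n=\Omega\cap\pi^{-1}\bigcup_{\gamma\in S_n}O_{R'}(\gamma)$$

has measure at least μ(Ω)/2. For $x\in\Omega_n$, take the first $\gamma\in S_n$ with $\pi x\in O_{R'}(\gamma)$. Put z=γ⁻¹x and

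$$\Theta_n(x)=\gamma f_\gamma g_zz=(\gamma f_\gamma g_z\gamma^{-1})x.$$

The element in parentheses lies in Γ by normality.

By Lemma 1, $D(\gamma,f_\gamma g_zz)\le R_*+1$. So $\pi\Theta_n(x)\in O_R(\gamma)$, and therefore $\Theta_n(x)$ determines γ. Thus $\Theta_n$ is at most #Ψ-to-one. By (6), its image $Y_n$ has measure at least μ(Ω)/(2#Ψ).

By (3), with errors independent of n and x,

$$\tau(z)=-\kappa_\theta(\gamma)+O(1),\qquad\tau(g_zz)=-\kappa_\theta(\gamma)+O(1),\qquad\tau(\Theta_n(x))=O(1).$$

The last estimate puts all $Y_n$ in one compact set. Since μ is Radon, $\limsup Y_n$ has positive measure.

The middle estimate puts $\tau(g_zz)$ within bounded distance of W. Hence $g_zz\in B(z_0m,r)e^{w+W}$ for one of finitely many pairs (m,w), and this finite list is independent of n and x.

Let E(m,w) be the set of y∈X for which there is a regular sequence $\gamma_n\in\Gamma_0$ with

$$\limsup D(\gamma_n,z_0)\le R_0-1,\qquad y\in\gamma_nB(z_0m,r)e^{w+W}\ \text{ for all }n.$$

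This is a $G_\delta$ set, and it is Γ-invariant by Lemma 2. Using the elements $\gamma f_\gamma$ and condition (i), we see that finitely many sets E(m,w) cover $\limsup Y_n$. By ergodicity, one of them is conull. ∎

### Step 2: proof of Theorem 7

The set H of ℓ∈L for which μ(·ℓ) is proportional to μ is a closed subgroup. Let h=gag⁻¹∈Γ with a∈M exp(int 𝔞⁺), and let ℓ be the image of a in L. By (F2), it suffices to prove ℓ∈H.

Apply Proposition 8 to z₀=gQ. For given r, call the sets (7) *boxes*. For a box $\mathcal B=\gamma B(z_0me^u,r)$, write $c\mathcal B=\gamma B(z_0me^u,cr)$. For small r, Lemma 1 shows that

$$\pi\mathcal B\subset O_{R_0+1}(\gamma),\qquad\operatorname{diam}\mathcal B\le4e^{R_0}r.$$

Let Ω⊂X be any compact set with diam τ(Ω)≤1.

**Claim 1.** *There is c, independent of Ω and r, such that for all small r there are finitely many disjoint boxes $\mathcal B$ meeting Ω whose enlargements $c\mathcal B$ cover at least half the measure of Ω.*

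Boxes are open, so finitely many boxes meeting Ω cover half of its measure. For each of them, (3) shows that $\kappa_\theta(\gamma)+u$ lies within bounded distance of τ(Ω).

Take two of them, $\mathcal B$ and $\mathcal B'$, with data (γ,u) and (γ′,u′). Since u−u′∈W, the vector $\kappa_\theta(\gamma')-\kappa_\theta(\gamma)$ lies within bounded distance of W. The bound is independent of Ω, r and w.

Suppose the two boxes meet and |γ|≤|γ′|. By (4), δ=γ⁻¹γ′ has $D(\delta,z_0)\le R_1$, where R₁ is independent of Ω, r and w. By Lemma 1, the set $\delta B(z_0me^{u'},r)$ has diameter at most $4e^{R_1}r$. It meets $B(z_0me^u,r)$. Hence $\mathcal B'\subset c\mathcal B$ with $c=1+4e^{R_1}$. Selecting boxes as in Lemma 4 proves the claim.

**Claim 2.** *There are k₀, q and c₁ such that, for all small r, there are $\ell_1,\dots,\ell_q\in L$ with $d_L(\ell_i,e)\le c_1r$ and*

$$h^kB(z_0,cr)\subset\bigcup_{i=1}^qB(z_0,r)\ell_i\ell^k\qquad\text{for all }k\ge k_0.\tag{8}$$

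Let $\mathfrak n_\theta^-$ be the Lie algebra of the unipotent radical opposite to $P_\theta$. The map $(Y,\ell')\mapsto(g\exp(Y)Q)\ell'$ on $\mathfrak n_\theta^-\times L$ gives bi-Lipschitz coordinates near z₀. In these coordinates, $z\mapsto h^kz\ell^{-k}$ is

$$(Y,\ell')\mapsto(\operatorname{Ad}(a)^kY,\ \ell^k\ell'\ell^{-k}).$$

For some c₁, points of B(z₀,cr) satisfy $\|Y\|\le c_1r$ and $d_L(\ell',e)\le c_1r$. Now $\operatorname{Ad}(a)^k\to0$ on $\mathfrak n_\theta^-$, and conjugation preserves $d_L$. So there is k₀, independent of r, such that for k≥k₀ each image point lies within r/2 of some $z_0\ell''$ with $d_L(\ell'',e)\le c_1r$. This ball in L is covered by a bounded number q of balls of radius r/2. Their centres $\ell_i$ satisfy (8), proving the claim.

Since $me^u$ is central in L and acts isometrically, (8) also holds with $z_0me^u$ in place of z₀.

Fix k≥k₀ and take the boxes from Claim 1. If x∈Ω lies in an enlargement $c\mathcal B$, choose the first such box and put

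$$\Theta(x)=\gamma h^k\gamma^{-1}x\in\bigcup_{i=1}^q\mathcal B\ell_i\ell^k.$$

For fixed i the sets $\mathcal B\ell_i\ell^k$ are disjoint, so Θ is at most q-to-one. Each box meets Ω and has diameter O(r). So the image of Θ lies in an O(r)-neighbourhood of $\Omega\ell^k$. Apply (6) and let r→0. Since μ is Radon,

$$\mu(\Omega)\le2q\,\mu(\Omega\ell^k).$$

By inner regularity, $\mu\ll\mu(\cdot\,\ell^k)$. Both measures are invariant and ergodic, so they are proportional. Thus $\ell^k\in H$ for all k≥k₀, and hence ℓ∈H. ∎

## 5. Proofs of Theorems A and B

From now on Γ₀=Γ, and (Γ,W) is ordered.

**Corollary 9.**

* *(a) Every Γ-ergodic invariant measure on $\mathcal H_\theta$ carried by $\Lambda_W\times\mathfrak a_\theta$ is a multiple of some $\mu_\nu$.*
* *(b) Let θ=Δ, and let μ be a Γ-ergodic invariant measure on G/N carried by $\pi^{-1}\Lambda_W$. Then μ is M°-invariant, and its image on G/MN is a multiple of an ergodic $\mu_\nu$. Up to scaling, the ergodic measures with this image are the M-translates of μ.*

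*Proof.* (a) By Theorem 7, $\mu(\cdot\,e^u)=e^{\psi(u)}\mu$ for a linear form ψ. So $e^{-\psi\circ\tau}\mu$ is invariant under translation by $\mathfrak a_\theta$, and is therefore a multiple of some ν⊗du.

(b) Theorem 7 and compactness give M°-invariance. The image of μ is Radon and ergodic, so (a) applies. The M-average of μ is a finite combination of its translates, and it is determined by the image. Two ergodic measures with the same M-average are therefore translates, up to scaling. ∎

For the rest of this section we work in setting (II). If ν is ψ-conformal and $R\ge R_*$, we have Quint's shadow lemma:

$$\nu(O_R(\gamma))\asymp e^{-\psi(\kappa_\theta(\gamma))}\qquad(\gamma\in\Gamma).\tag{9}$$

Indeed, by Lemma 3(a), the Φ⁻¹-translates of {D(γ,·)≤R} cover $\mathcal F_\theta$. So this set has measure bounded below independently of γ. Now use conformality and (3).

**Lemma 10.** *Let $\nu_i$ be $\psi_i$-conformal for i=1,2, with $\nu_1(\Lambda_W)=1$. If $(\psi_2-\psi_1)\circ\kappa_\theta$ is bounded above on each Γ(R), then $\nu_1\ll\nu_2$.*

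*Proof.* Let $R\ge R_*$, let $E\subset\Lambda_{W,R}$ be Borel, and let U⊃E be open. By Lemma 2, E is covered by those $O_R(\gamma)$, γ∈Γ(R), that lie in U. By Lemma 4 and (9), any finite union of these shadows has ν₁-measure at most

$$\sum_{S'}\nu_1(O_{R'}(\gamma))\le C\sum_{S'}\nu_2(O_R(\gamma))\le C\nu_2(U),$$

where C is independent of U and of the finite family. Hence ν₁(E)≤Cν₂(E). ∎

Call a subset of $\mathfrak a_\theta$ *coarsely dense* if it is ρ-dense for some finite ρ.

**Proposition 11.** *Let ν be ψ-conformal, and put $\omega(\gamma)=e^{-\psi(\kappa_\theta(\gamma))}$.*

* *(a) If $\nu(\Lambda_W)>0$, then $\sum_{\Gamma(R)}\omega(\gamma)=\infty$ for some R.*
* *(b) If this sum diverges for some R and $\kappa_\theta(\Gamma)+W$ is coarsely dense, then $\nu(\Lambda_W)=1$.*

In [BLLO, Thm. 1.4], the implication from divergence to full measure requires a "balanced" hypothesis. Inequality (10) below replaces it. The rest is the usual second moment argument.

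*Proof.* Part (a) follows from (9) and the Borel–Cantelli lemma.

For (b), let $\kappa_\theta(\Gamma)+W$ be ρ-dense and put $R_1=R_*+\rho+1$. Let $\Sigma_R(T)$ be the sum of ω(γ) over γ∈Γ(R) with |γ|≤T. We claim that for every R there is $C_R$ with

$$\Sigma_R(T)\le C_R\,\Sigma_{R_1}(T+C_R)\quad\text{for all }T.\tag{10}$$

Since $\kappa_\theta(\Gamma(R))$ is bounded modulo W, there is a finite set Ψ⊂Γ such that each γ∈Γ(R) has some g∈Ψ with $\operatorname{dist}(\kappa_\theta(\gamma)+\kappa_\theta(g),W)\le\rho+1$. By Lemma 3(b), γfg∈Γ(R₁) for some f∈Φ. The map γ↦γfg is boundedly many-to-one and changes $\kappa_\theta$ by a bounded amount. This proves (10). In particular, $\Sigma_{R_1}(T)\to\infty$.

Consider the events $O_\gamma=O_{R_1}(\gamma)$ for γ∈Γ(R₁) with T₀≤|γ|≤T. Suppose $O_\gamma$ meets $O_{\gamma'}$ and |γ|≤|γ′|. By (4), δ=γ⁻¹γ′ satisfies

$$\delta\in\Gamma(R_2),\qquad\omega(\gamma')\le C\omega(\gamma)\omega(\delta),\qquad|\delta|\le T-T_0+C,$$

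where R₂ and C are independent of T₀ and T. Fix $T_0\ge C+C_{R_2}$. By (9) and (10), for large T,

$$\sum_{\gamma,\gamma'}\nu(O_\gamma\cap O_{\gamma'})\le C'\,\Sigma_{R_1}(T)^2\le C''\Big(\sum_\gamma\nu(O_\gamma)\Big)^2.$$

The Kochen–Stone lemma gives $\nu(\Lambda_{W,R_1})>0$.

If the complement of $\Lambda_W$ had positive measure, the normalized restriction of ν to it would be ψ-conformal. That would contradict what we have just proved. ∎

**Lemma 12.** *For v∈int 𝔞⁺, the set κ(Γ)+ℝv is coarsely dense in 𝔞 if and only if $v\in\operatorname{int}\mathcal L_\Gamma$.*

*Proof.* If $v\notin\operatorname{int}\mathcal L_\Gamma$, the line ℝv misses this open convex cone. So some nonzero linear form vanishes on v and is nonnegative on $\mathcal L_\Gamma$. By (F1) it is bounded below on κ(Γ)+ℝv, which is therefore not coarsely dense.

Suppose $v\in\operatorname{int}\mathcal L_\Gamma$. By (F1), there are loxodromic $h_1,\dots,h_s\in\Gamma$ whose Jordan projections $\lambda_i$ span a convex cone with v in its interior. Then $\sum_i\mathbb N\lambda_i+\mathbb Rv$ is coarsely dense. We have $\kappa(h_i^k)=k\lambda_i+O(1)$. Applying Lemma 3(b) s−1 times shows that every point of $\sum_i\mathbb N\lambda_i$ lies within bounded distance of κ(Γ). ∎

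### Proof of Theorem A

Take θ=Δ and W=ℝv, and use Lemma 5. Averaging over M and taking ergodic components shows that $\mathcal R_v$ carries an N-invariant measure exactly when $\Lambda_W\times\mathfrak a$ carries a Γ-ergodic invariant measure.

*Uniqueness.* By Corollary 9, two such ergodic measures are multiples of $\mu_{\nu_1}$ and $\mu_{\nu_2}$, with forms ψ₁ and ψ₂. We may assume ψ₁(v)≥ψ₂(v). On Γ(R) we have

$$\kappa(\gamma)=\|\kappa(\gamma)\|v+O(1).\tag{11}$$

So Lemma 10 gives $\mu_{\nu_1}\ll\mu_{\nu_2}$, and the two measures are proportional. By ergodic decomposition, $\mathcal R_v$ carries at most one MN-invariant measure up to scaling.

*Necessity in part 1.* Let $\mu_\nu$ be such an ergodic measure, with form ψ. By (F3), $\psi(v)\ge\psi_\Gamma(v)$. Proposition 11(a) and (11) then give (1).

Apply Proposition 8 with any z₀ and a small r. By (3), a point x of the set (7) satisfies τ(x)∈κ(γ)+w+ℝv+O(1). The measure $\tau_*\mu_\nu$ has full support in 𝔞. Hence κ(Γ)+ℝv is coarsely dense, and $v\in\operatorname{int}\mathcal L_\Gamma$ by Lemma 12.

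*Sufficiency in part 1.* Suppose $v\in\operatorname{int}\mathcal L_\Gamma$ and (1) holds. By concavity there is a linear form $\psi\ge\psi_\Gamma$ with equality at v. By (F3) there is a ψ-conformal measure ν on Λ. Lemma 12, (11) and Proposition 11(b) give $\nu(\Lambda_W)=1$. So $\mathcal R_v$ carries the Burger–Roblin measure of ν.

This proves parts 1 and 2. Part 3 follows from Corollary 9(b). ∎

### Proof of Theorem B

Take $W=\mathfrak a_\theta$ and use Lemma 6. By Corollary 9(a) and Proposition 11(a), every ergodic measure has the stated form.

Conversely, let ν be ψ-conformal with divergent series. By Proposition 11(b), $\nu(\Lambda_\theta^c)=1$. By Corollary 9(a), the ergodic decomposition of $\mu_\nu$ can be written as $\int\mu_{\nu_s}\,d\rho(s)$, where $\nu_s$ is $\psi_s$-conformal. Pushing forward by τ gives $\int e^{(\psi_s-\psi)(u)}d\rho(s)=1$ for almost every u. So for almost every (u,u′),

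$$\int\Big(e^{(\psi_s-\psi)(u)/2}-e^{(\psi_s-\psi)(u')/2}\Big)^2d\rho(s)=1+1-2=0.$$

Hence $\psi_s=\psi$ for almost every s. For such s, Lemma 10 gives $\mu_\nu\ll\mu_{\nu_s}$. Therefore $\mu_\nu$ is ergodic. The last assertion is Corollary 9(b). ∎

## 6. Proof of Theorem C

A Borel Anosov group is Δ-transverse, acts cocompactly on triples of distinct points of Λ, and has only conical limit points [KLP].

We use the following fact, which follows from the description of limits in Lemma 6. Let $(g_n)$ be regular with $g_n\to x$ and $g_n^{-1}\to y$. Let $\xi_n$ converge to a flag transverse to y. Then

$$g_n\xi_n\to x\qquad\text{and}\qquad\sigma(g_n,\xi_n)=\kappa(g_n)+O(1).\tag{12}$$

**Proposition 13.** *If Γ is Borel Anosov with generic triples and ξ∉Λ, then ‖σ(γ,ξ)‖→∞ as γ→∞ in Γ.*

*Proof.* Suppose $\sigma(\gamma_n^{-1},\xi)$ is bounded along distinct elements. We pass to subsequences freely. Assume $\gamma_n\to x$, $\gamma_n^{-1}\to q$ and $\gamma_n^{-1}x\to q_1$. Choose z∈Λ∖{x} and p∈Λ∖{q,q₁}. The points $y_n=\gamma_np$ converge to x and eventually differ from x.

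By cocompactness there are $\delta_n\in\Gamma$ with

$$\delta_n^{-1}(x,y_n,z)\to(x',y',z'),$$

where x′,y′,z′ are distinct. Since $y_n\to x$, we have $\delta_n\to\infty$.

Write (x,z)=(gP,gw₀P). The stabilizer of (P,w₀P) is MA. Hence $\delta_n=ge^{u_n}b_n^{-1}$, with $u_n\in\mathfrak a$, $b_n\to b$ and (x′,z′)=(bP,bw₀P).

We may assume all $u_n$ lie in one chamber $s_1\mathfrak a^+$. Since $(\delta_n)$ is regular, $\delta_n\to gs_1P$ and $\delta_n^{-1}\to bs_1w_0P$. By genericity, y′ is transverse to the latter flag. So (12) gives $y_n\to gs_1P$, which forces s₁=e. Thus $\alpha(u_n)\to\infty$ for all α∈Δ.

By the Bruhat decomposition, $\xi=gn_0sP$ with n₀∈N and s a Weyl element. We have s≠e because ξ≠x. Since $e^{-u_n}n_0e^{u_n}\to e$,

$$\delta_n^{-1}\xi\to bsP,\qquad\sigma(\delta_n^{-1},\xi)=-s^{-1}u_n+O(1).\tag{13}$$

Put $\eta_n=\delta_n^{-1}\gamma_n$. We claim that

$$\sigma(\eta_n^{-1},\delta_n^{-1}\xi)=\kappa(\eta_n^{-1})+O(1).\tag{14}$$

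This is clear if $\eta_n$ is bounded. Otherwise assume $\eta_n\to y''$ and $\eta_n^{-1}\to q'$.

Recall that $\gamma_n^{-1}x\to q_1\ne p$ and $\gamma_n^{-1}z\to q\ne p$. If q′=p, applying $\eta_n$ to these two sequences gives x′=y″=z′, which is false. So q′≠p, and $y''=\lim\eta_np=y'$. By genericity, bsP is transverse to y′. Now (12) gives (14).

Adding (13) and (14), we obtain

$$\sigma(\gamma_n^{-1},\xi)=\kappa(\eta_n^{-1})-s^{-1}u_n+O(1).$$

So $s^{-1}u_n$ stays within bounded distance of 𝔞⁺. But s≠e, so some simple root tends to −∞ along $s^{-1}u_n$. This is a contradiction. ∎

**The classification.** By Proposition 13, τ(γx)→∞ for every x∈G/N outside π⁻¹Λ. So Γx is closed, and the corresponding N-orbit in Γ\G is closed.

For an ergodic measure, almost every orbit is dense in the support. Hence an ergodic measure carried by the complement of $\mathcal E$ lives on one closed orbit. Measures carried by $\mathcal E$ are covered by Theorem B, or by [CK2].

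**Hitchin groups.** These are Borel Anosov, and their triples of distinct limit flags are positive [La, FG]. This means that, in a suitable basis, x and z are the standard ascending and descending flags and y=ux. Here u is lower triangular unipotent, and all its minors not forced to vanish by triangularity are positive.

In particular, all k×k minors of the first k columns of u are nonzero. So y is transverse to every coordinate flag. This is the generic triple condition.

**A counterexample without generic triples.** Let G=SL₃(ℝ) and Π=ℝ²×{0}. Choose hyperbolic a,b∈SL₂(ℝ)×{1} with positive eigenvalues and four distinct eigenlines in Π. They are loxodromic in G. Their attracting and repelling flags have the form (l, l⊕ℝe₃), and are pairwise transverse.

Choose a loxodromic c with positive eigenvalues that generates a Zariski dense subgroup of a maximal torus. Take its eigenbasis generic, so that:

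* the six attracting and repelling flags are pairwise transverse;
* no eigenline of c lies in Π;
* log a has a nonzero component in every root space of that torus.

For large n, ping-pong shows that Γ=⟨aⁿ,bⁿ,cⁿ⟩ is a Schottky group. The Lie algebra of its Zariski closure contains that of the torus and contains log a, so it is 𝔰𝔩₃. Thus Γ is a Zariski dense Schottky group, and hence Borel Anosov (see [LLLO, §1]). Limits of reduced words beginning with $c^{\pm n}$ lie near the attracting or repelling flag of c, so their lines are not in Π.

Identify G/MN with the set of pairs (±p,±f), where p is a nonzero vector, f is a nonzero linear form, and f(p)=0. Let f₀ be the third coordinate form. The subgroup Γ₁=⟨aⁿ,bⁿ⟩ preserves {f=±f₀}≅(Π∖{0})/±. This space carries the Burger–Roblin measure μ₁ of the convex cocompact group Γ₁<SL₂(ℝ), which is ergodic and has no atoms. Put

$$\mu=\sum_{\gamma\in\Gamma/\Gamma_1}\gamma_*\mu_1.$$

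The nontrivial cosets are represented by reduced words γ ending in $c^{\pm n}$. Along distinct such words, every limit of γ⁻¹/‖γ⁻¹‖ has image not contained in Π. Hence ‖f₀∘γ⁻¹‖→∞, and the sum is locally finite.

So μ is a Γ-invariant ergodic Radon measure without atoms. Its f-coordinate takes only countably many values. The same holds for the ergodic components of its lift to the finite cover G/N.

These components are not A-quasi-invariant, because A rescales f. They are not carried by single orbits, because they have no atoms. They therefore give N-ergodic measures on Γ\G of neither kind listed in Theorem C. ∎
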